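\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\form}[1]{\langle #1\rangle}

\begin{document}
\title{The De Morgan formula size of modular counting is superquadratic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Khrapchenko proved in 1971 that parity needs De Morgan formulas of size $n^2$, which is optimal up to a constant factor. His method gives $\Omega(n^2)$ for counting modulo any fixed $q$, and for $q\ge 3$ no better lower bound has been known. We prove:
\begin{enumerate}[(i)]
\item For every $q\ge3$, counting modulo $q$ needs De Morgan formulas of size $\omega(n^2)$. Formulas of size $O(n^2)$ cannot even predict it noticeably better than a constant does.
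\item A symmetric function with formulas of size $O(n^2)$ is a constant, parity or the negation of parity, except on inputs of weight $o(n)$ or $n-o(n)$.
\end{enumerate}
Both results rest on a structure theorem. After a suitable random restriction with $m$ free variables, a formula of quadratic size has almost all of its Fourier spectrum on $2^{o(m)}$ sets.
\end{abstract}

\section{Introduction}

Counting is one of the oldest test cases for lower bounds on formula size. Let $L(f)$ be the least number of leaves of a De Morgan formula for $f$, that is, a formula built from literals with binary $\wedge$ and $\vee$. Let $\MOD_q^n(x)$ be $1$ if $q$ divides the number of ones in $x\in\{0,1\}^n$, and $0$ otherwise. Khrapchenko's method \cite{Khr} gives $L(\MOD_q^n)=\Omega(n^2)$ for every fixed $q\ge2$, and this is tight for $q=2$. For larger $q$, all known formulas are bigger. They have size $O(n^{2.59})$ for $q=3$, size $O(n^2\log^2n)$ for $q=4$, and size $O(n^{3.22})$ for $q=5$; see \cite{FMP,Ser}. To our knowledge, it has remained open whether $L(\MOD_q^n)=O(n^2)$ for any $q\geq3$.

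Over richer bases, parity has long been known to be exceptional. If all binary gates are allowed, it has formulas of linear size. Continuing work of Hodes and Specker \cite{HS}, Fischer, Meyer and Paterson \cite{FMP} showed that $\MOD_q^n$ needs size $\Omega(n\log n)$ for $q\ge3$, and Cherukhin \cite{Che} extended this to all finite bases.

For De Morgan formulas, the usual tools stop at $n^2$. Fractional covers \cite{KKN}, quantum adversary bounds \cite{LLS} and, more generally, convex measures \cite{HJKP} cannot prove superquadratic bounds. The shrinkage theorem \cite{Has,Tal} gives nearly cubic bounds for functions that contain a large look-up table, but for $\MOD_q^n$ it only returns $\Omega(n^2)$. We prove the following.

\begin{theorem}\label{thm:mod}
Fix $q\ge3$ and $K>0$. Every De Morgan formula with $n$ variables and at most $Kn^2$ leaves agrees with $\MOD_q^n$ on at most a $1-1/q+o(1)$ fraction of all inputs. In particular, $L(\MOD_q^n)=\omega(n^2)$.
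\end{theorem}

The constant $0$ already achieves agreement $1-1/q+o(1)$. We do not obtain a useful rate in $\omega(n^2)$, but the upper bound for $q=4$ shows that in general at most a polylogarithmic factor can be gained.

The reason behind Theorem~\ref{thm:mod} applies to all functions. It is known that formulas of subquadratic size have their Fourier spectrum concentrated on sets of size $o(n)$ \cite{IK,Tal}. At quadratic size this fails, because of parity. We show that after a random restriction the spectrum is still concentrated on few sets, although these may be large. Let $\RR_p$ be the random restriction that leaves each variable free with probability $p$ and otherwise sets it to a random bit.

\begin{theorem}\label{thm:structure}
For all $K,\tau>0$ there is a $J$ such that the following holds for all large $n$. For every De Morgan formula $F$ with $n$ variables and at most $Kn^2$ leaves there is a $p\ge2^{-J}$ and, for each restriction $\rho$ with $m$ free variables, a family $\SSS_\rho$ of at most $2^{\tau m}$ sets, such that $f=(-1)^F$ satisfies
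\[
 \E_{\rho\sim\RR_p}\sum_{S\notin\SSS_\rho}\widehat{f|_\rho}(S)^2\ \le\ \tau .
\]
\end{theorem}

The same argument can be run on two slices of the cube. It then gives a De Morgan counterpart of the qualitative content of \cite{FMP}.

\begin{theorem}\label{thm:sym}
For all $K,\delta>0$ and all large $n$, every symmetric function $f$ of $n$ variables with $L(f)\le Kn^2$ agrees with a constant, with parity or with the negation of parity on all inputs of weight between $\delta n$ and $(1-\delta)n$.
\end{theorem}

Several ingredients are borrowed. We label the syntax tree with rectangles, following Karchmer and Wigderson \cite{KW}. Bounding a bilinear form by the square roots of the areas of these rectangles is the spectral form of Khrapchenko's argument \cite{LLS}. We also use Tal's bound on the degree of a restricted formula \cite{Tal}, tree splitting in the style of Brent \cite{Bre}, and an edge-counting argument like that of Boppana \cite{Bop}. The new step is to follow the total weight of the leaves through a sequence of restrictions. It can only decrease, and where it is almost stationary, small subformulas behave like parities.

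Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:main} contains the main estimate. From it we derive Theorems~\ref{thm:structure} and~\ref{thm:mod} in Section~\ref{sec:mod}, and Theorem~\ref{thm:sym} in Section~\ref{sec:sym}.

\section{Preliminaries}\label{sec:prelim}

We write $|x|$ for the number of ones in $x$, and $x+e_i$ for $x$ with its $i$-th bit flipped. We put $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$, and $H$ is the binary entropy function. For a function $g$ with any range, $d(g)$ is the number of variables on which $g$ depends. All formulas are De Morgan formulas.

We use two published results. Tal \cite{Tal} showed that, for an absolute constant $C'$, every formula $G$ with $s$ leaves satisfies
\[
 \Pr_{\rho\sim\RR_p}[\deg(G|_\rho)=k]\le(C'p\sqrt s)^k\qquad(k\ge1),
\]
where $\deg$ is the degree over the reals. Nisan and Szegedy \cite{NS} showed that a Boolean function of degree $k$ depends on at most $k2^{k-1}$ variables. Summing over $k\ge2$, we obtain constants $c_0\in(0,1]$ and $C_0$ such that, with $d=d(G|_\rho)$,
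\begin{equation}\label{eq:tal}
 \E_{\rho\sim\RR_p}\big[d^4\,\mathbf 1_{d\ge2}\big]\le C_0p^2s\qquad\text{whenever } p\sqrt s\le c_0 .
\end{equation}

\paragraph{The labelled syntax tree.}
Each node $v$ of a formula $F$ carries a rectangle $R_v=A_v\times B_v$. The root carries $F^{-1}(0)\times F^{-1}(1)$. At an $\vee$-node, both children inherit $A_v$, and each $y\in B_v$ is passed to a child that is true on $y$. At an $\wedge$-node, both children inherit $B_v$, and each $x\in A_v$ is passed to a child that is false on $x$. If both children qualify, we take the one with fewer leaves, or the left one in case of a tie.

Thus $R_v$ is the disjoint union of the rectangles of the children of $v$. The subformula $F_v$ rooted at $v$ is $0$ on $A_v$ and $1$ on $B_v$.

\paragraph{Two settings.}
We use a random sequence of restrictions $\rho_0,\rho_1,\dots$, each extending the previous one, where $\rho_0$ fixes nothing. Each restriction $\rho$ comes with two probability measures $\alpha_\rho,\beta_\rho$ on its subcube, and each index $j$ with a number $\kappa_j$.
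\begin{itemize}
\item In the \emph{cube setting}, each step fixes each free variable with probability $1/2$ to a random bit. Both measures are uniform on the subcube, and $\kappa_j=2^{-j}n$.
\item In the \emph{slice setting}, $n$ is even and $\rho_j$ has $2k_j$ free variables, where $k_j=\lfloor2^{-j-1}n\rfloor$. Each step fixes a random set of the appropriate size by a random assignment with equally many zeros and ones. The measures $\alpha_\rho$ and $\beta_\rho$ are uniform on the points of the subcube of weight $n/2-1$ and $n/2+1$, respectively, and $\kappa_j=2k_j+2$.
\end{itemize}
The indices $j$ will stay bounded as $n\to\infty$. Both settings have the following properties.
\begin{enumerate}[(R1)]
\item Let $j<j'$ and $r=\kappa_{j'}/\kappa_j$. Given $\rho=\rho_j$, draw $\rho'=\rho_{j'}$ and then $x\sim\alpha_{\rho'}$. Then $x\sim\alpha_\rho$. Conditioned on $x$, any given variable is free in $\rho'$ with probability at most $r$, and any two are both free with probability at most $r^2$. The same holds for $\beta$.
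\item We have $\kappa_j=(1+o(1))2^{-j}n$. On any set of boundedly many variables, the law of $\rho_j$ tends to $\RR_{2^{-j}}$, uniformly in the set.
\end{enumerate}
To see (R1) for slices, note that given $x$, the free variables of $\rho'$ are a random $k_{j'}\mp1$ of its $k_j\mp1$ free ones and a random $k_{j'}\pm1$ of its $k_j\pm1$ free zeros.

The \emph{weight} of a rectangle under $\rho$ is
\[
 w_\rho(P\times Q)=\sqrt{\alpha_\rho(P)\,\beta_\rho(Q)} .
\]
The squared weights of pairwise disjoint rectangles $R_i$ sum to at most $1$. Hence, for any numbers $d_i$,
\begin{equation}\label{eq:cs}
 \sum_i d_i\,w_\rho(R_i)\le\Big(\sum_i d_i^2\Big)^{1/2}.
\end{equation}

\section{An estimate for formulas of quadratic size}\label{sec:main}

\subsection{The main estimate}

In the next two definitions, $\rho$ has $m$ free variables and $S$ ranges over sets of free variables.

\begin{definition}[gauge]
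Let $0<\lambda<1/2$. A \emph{$\lambda$-gauge} is a function $\gamma$ with $0\le\gamma(S)\le\min\{|S|,\lambda m\}$ for all $S$, and with $\gamma(S)<\lambda m$ for at most $2^{(H(\lambda)+3\lambda)m+1}$ sets $S$.
\end{definition}

\begin{definition}[the form of $\gamma$]
For any real function $\gamma$ and any set $Z$ of pairs of inputs, let
\[
 \form{Z}_\gamma=\sum_{(x,y)\in Z}\sqrt{\alpha_\rho(x)\beta_\rho(y)}\;2^{-m}\sum_S\gamma(S)\chi_S(x)\chi_S(y).
\]
\end{definition}

This is additive in $Z$ and linear in $\gamma$. For a rectangle it equals $\sum_S\gamma(S)\,u_P(S)\,v_Q(S)$, where
\[
 u_P(S)=2^{-m/2}\sum_{x\in P}\sqrt{\alpha_\rho(x)}\,\chi_S(x),\qquad
 v_Q(S)=2^{-m/2}\sum_{y\in Q}\sqrt{\beta_\rho(y)}\,\chi_S(y).
\]
By Parseval and Cauchy--Schwarz,
\begin{equation}\label{eq:sup}
 |\form{P\times Q}_\gamma|\le\max_S|\gamma(S)|\cdot w_\rho(P\times Q).
\end{equation}

\begin{theorem}[main estimate]\label{thm:main}
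Let $K,\delta>0$ and $0<\lambda<1/2$. There is a $J$ such that the following holds in both settings for all large $n$. For every formula $F$ with $n$ variables and at most $Kn^2$ leaves, there are an index $j<J$ and $\lambda$-gauges $\gamma_\rho$ such that
\[
 \E_{\rho=\rho_j}\big|\form{F^{-1}(0)\times F^{-1}(1)}_{\gamma_\rho}\big|\ \le\ \delta\kappa_j .
\]
\end{theorem}

Here is the plan. If $\gamma$ changes by at most $1$ when an element is added to $S$, then every leaf contributes at most its weight to the form. This is Khrapchenko's argument, and it bounds the form by $\sqrt K\kappa_j$. To do better, we find a scale $j$ at which most subformulas of a certain size act like a single parity $\chi_W$. We then make $\gamma$ nearly invariant under $S\mapsto S\triangle W$, so that such a subformula costs about as much as one leaf. There are too many sets $W$ to do this for all of them at once, so we let $\gamma$ vary slowly along the syntax tree.

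\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that $F$ has at least $n$ leaves, since otherwise we can take a disjunction of copies of $F$. We use parameters $s_1\le1/2$, $s_2\ge1$, $s_3\ge2s_2$ and $D\ge2$, to be chosen later.

\begin{definition}[twigs and chunks]
A \emph{twig} at scale $j$ is a maximal subformula with at most $s_34^j$ leaves. It is \emph{tiny} if it has fewer than $s_14^j$ leaves, \emph{large} if it has at least $s_24^j$ leaves, and \emph{medium} otherwise.

A \emph{run} is a maximal downward path of nodes each of which has a tiny twig as a child. We cut each run greedily into subpaths, called \emph{chunks}, whose tiny twigs have at most $4^j$ leaves in total. Every chunk except the last one of its run then has more than $4^j/2$ such leaves.
\end{definition}

For large $n$ the root lies strictly above the twigs. A tiny twig has fewer leaves than its sibling, and the sibling is not a tiny twig.

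Consider a chunk $v_1,\dots,v_t$ with tiny twigs $G_1,\dots,G_t$, and let $v'$ be the other child of $v_t$. Call $G_i$ \emph{decisive} on $x$ if $v_i$ is an $\wedge$-node and $G_i(x)=0$, or $v_i$ is an $\vee$-node and $G_i(x)=1$. The \emph{exit function} $e$ of the chunk maps $x$ to the value of the first decisive twig, or to $*$ if there is none.

By our tie-breaking rule, $e$ is $0$ on $A_{v_1}\setminus A_{v'}$, it is $1$ on $B_{v_1}\setminus B_{v'}$, and it is $*$ on $A_{v'}\cup B_{v'}$. The union of the rectangles of the $G_i$ is
\begin{equation}\label{eq:two}
 R_{v_1}\setminus R_{v'}\ =\ \big((A_{v_1}\setminus A_{v'})\times B_{v_1}\big)\ \sqcup\ \big(A_{v'}\times(B_{v_1}\setminus B_{v'})\big).
\end{equation}
In each of these two rectangles, $e$ takes disjoint sets of values on the two sides.

\begin{definition}[almost linear]
A twig with root $u$ and $w_\rho(R_u)>0$ is \emph{almost linear} under $\rho$ if there are a set $W_u$ of free variables and a sign $c$ with the following property. We have $\chi_{W_u}=c$ on all but a $D^{-2}$ fraction of the $\alpha_\rho$-measure of $A_u$, and $\chi_{W_u}=-c$ on all but a $D^{-2}$ fraction of the $\beta_\rho$-measure of $B_u$.
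\end{definition}

Most of the work lies in the following lemma, which we prove in Section~\ref{sec:key}.

\begin{lemma}\label{lem:key}
There are a constant $C\ge2$ and a function $\psi$ with $\psi(s)\to0$ as $s\to0$ such that the following hold. In each part, $n$ is large in terms of all other parameters, and $F$ has at most $Kn^2$ leaves.
\begin{enumerate}[(a)]
\item If $G$ is a formula with at most $t4^j$ leaves, where $t\ge1$, then $\E\,d(G|_{\rho_j})^4\le(Ct)^4$.
\item The exit function $e$ of a chunk at scale $j$ satisfies $\E\,d(e|_{\rho_j})^2\le\psi(s_1)$.
\item For all $s_1,s_2$ and $\xi>0$ there is an $s_3\geq 2s_2$ such that, for all large $J$ and all but at most $J/3$ of the indices $j<J$, the medium twigs at scale $j$ have at most $\xi Kn^2$ leaves in total.
\item For all $K,D$ and $\xi>0$, all large $J$ and all but at most $J/3$ of the indices $j<J$, the following holds. The twigs $F_u$ at scale $j$ that have $d(F_u|_{\rho_j})\le D$ and are not almost linear have expected total weight at most $\xi\kappa_j$.
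\end{enumerate}
\end{lemma}

We need two further lemmas. The first bounds the contribution of one rectangle. Say that $\gamma$ is \emph{$W$-smooth} if $|\gamma(S)-\gamma(S\triangle W)|\le1$ for all $S$, and \emph{smooth} if it is $\{i\}$-smooth for every free variable $i$.

\begin{lemma}\label{lem:rect}
Let $P,Q$ be subsets of the subcube of $\rho$.
\begin{enumerate}[(a)]
\item If $\gamma$ is $W$-smooth, and $\chi_W$ is constant on $P$ and has the opposite value on $Q$, then $|\form{P\times Q}_\gamma|\le w_\rho(P\times Q)$.
\item If $\gamma$ is smooth and $g$ takes disjoint sets of values on $P$ and $Q$, then $|\form{P\times Q}_\gamma|\le d(g|_\rho)\,w_\rho(P\times Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The product $u_P(S)v_Q(S)$ changes sign when $S$ is replaced by $S\triangle W$. So we may replace $\gamma(S)$ by $\frac12(\gamma(S)-\gamma(S\triangle W))$ and apply \eqref{eq:sup}.

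(b) Order the variables on which $g|_\rho$ depends. Every pair in $P\times Q$ differs in one of them. The pairs that first differ in the $i$-th variable form rectangles $P_\sigma\times Q_\sigma$, indexed by the values $\sigma$ of $x$ on the first $i$ variables. The $P_\sigma$ are pairwise disjoint, and so are the $Q_\sigma$. By Cauchy--Schwarz, these rectangles have total weight at most $w_\rho(P\times Q)$. Apply (a) to each of them and sum over $i$.
\end{proof}

Next, consider a binary tree with $N$ marked leaves. A \emph{cut node} is a node both of whose children have a marked leaf at or below them. A \emph{block} is the set of leaves below a node $v$, possibly minus those below a descendant $v'$ of $v$.

\begin{lemma}\label{lem:split}
There is a rooted tree of blocks, called the \emph{hierarchy}, with the following properties.
\begin{enumerate}[(a)]
\item Its root is the set of all leaves. A block with $\omega\ge2$ marked leaves is partitioned into at most five children, each with at most $\omega/2$ marked leaves. All other blocks are terminal.
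\item In each block, $v$ is the root, a cut node or a child of a cut node, and $v'$ (if present) is a cut node.
\item For $k\ge1$, the blocks with $2^k\le\omega<2^{k+1}$ are pairwise disjoint, so there are at most $N/2^k$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
If the block has no $v'$, take a lowest node $z$ at or below $v$ with more than $\omega/2$ marked leaves below it. This is a cut node. Split the block into the part outside the subtree of $z$ and the two subtrees of the children of $z$.

Otherwise, let $z$ be the last node on the path from $v$ to $v'$ that has more than $\omega/2$ of the block's marked leaves below it. Its child off the path has a marked leaf below it, by the choice of $z$, and its child on the path lies at or above $v'$. So $z$ is a cut node. Split the block at $z$ into three parts as before. Only the subtree off the path can have more than $\omega/2$ marked leaves, and in that case we split it into three by the first rule.

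Empty parts are discarded. Part (c) follows from (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose the parameters in the following order.
\begin{enumerate}[1.]
\item Take $s_2$ with $12\sqrt{2K/s_2}\le\delta/4$.
\item Take $s_1$ with $\sqrt{24K\psi(s_1)}\le\delta/4$.
\item Take $\xi\le s_1$ with $Cs_2\sqrt{2K\xi/s_1}\le\delta/4$, and let $s_3$ be given by Lemma~\ref{lem:key}(c) for this $\xi$.
\item Put $D=\lceil(Cs_3)^2\rceil$.
\item Take $J$ large enough for Lemma~\ref{lem:key}(c), and for Lemma~\ref{lem:key}(d) with $\delta/(4D)$ in place of $\xi$.
\end{enumerate}
Fix an index $j<J$ that is good for both (c) and (d). Put $\kappa=\kappa_j$ and $M=Kn^24^{-j}$, so that $M\le2K\kappa^2$ for large $n$.

There are $N\le M/s_2$ large twigs and $N'\le\xi M/s_1$ medium twigs. Deleting the tiny twigs and contracting the runs leaves a binary tree with $N+N'$ leaves, and each run sits directly above one of its nodes. So there are at most $2(N+N')\le4M$ runs, and at most $6M$ chunks.

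\medskip\noindent\emph{Step 1: The gauge.}
Apply Lemma~\ref{lem:split} to the tree whose leaves are the twigs, marking the large ones. No node of a run is a cut node. By part (b) of that lemma, all tiny twigs of a run therefore lie in the same terminal block. For a block $\BB$, let $Z_\BB$ be the union of the rectangles of its twigs. It has the form $R_v$ or $R_v\setminus R_{v'}$, so as in \eqref{eq:two} it is a disjoint union of at most two rectangles.

Fix $\rho=\rho_j$ with $m$ free variables. Define an undirected graph on the pairs $(\BB,S)$, where $\BB$ is a block of the hierarchy and $S$ is a set of free variables. We join $(\BB,S)$ to
\begin{itemize}
\item $(\BB',S)$, if $\BB'$ is the parent or a child of $\BB$;
\item $(\BB,S\triangle\{i\})$, for every free variable $i$;
\item $(\BB,S\triangle W_u)$, if $\BB$ is terminal and contains a large, almost linear twig $F_u$.
\end{itemize}
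Let $\gamma_\BB(S)$ be the minimum of $\lambda m$ and the distance from $(\text{root},\emptyset)$ to $(\BB,S)$. Every $\gamma_\BB$ is smooth, and it is $W_u$-smooth in the third case. If $\BB'$ is the parent of $\BB$, then $|\gamma_{\BB'}-\gamma_\BB|\le1$.

Put $\gamma_\rho=\gamma_{\text{root}}$. Clearly $\gamma_\rho(S)\le|S|$. A terminal block contains at most one large twig, so the steps of the first and third kind in a walk form a word over seven letters. The endpoint of the walk is determined by this word and by the set of variables toggled an odd number of times by steps of the second kind. Hence $\gamma_\rho(S)<\lambda m$ for at most $2\cdot8^{\lambda m}\cdot2^{H(\lambda)m}$ sets $S$. So $\gamma_\rho$ is a $\lambda$-gauge.

\medskip\noindent\emph{Step 2: Moving down the hierarchy.}
By additivity and linearity,
\begin{equation}\label{eq:tele}
 \form{F^{-1}(0)\times F^{-1}(1)}_{\gamma_\rho}
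 =\sum_{\BB\ne\text{root}}\form{Z_\BB}_{\gamma_{\text{parent}(\BB)}-\gamma_\BB}
 +\sum_{\BB\text{ terminal}}\form{Z_\BB}_{\gamma_\BB}.
\end{equation}
The children of the blocks in Lemma~\ref{lem:split}(c) give at most $10N/2^k$ pairwise disjoint rectangles. By \eqref{eq:sup} and \eqref{eq:cs}, the first sum has absolute value at most $\sum_{k\ge1}\sqrt{10N/2^k}\le8\sqrt N$.

\medskip\noindent\emph{Step 3: The terminal blocks.}
The second sum splits into contributions of large twigs, medium twigs and chunks. We bound their absolute values. For a twig $F_u$ write $d_u=d(F_u|_\rho)$. By Lemma~\ref{lem:rect}(b), it contributes at most $d_uw_\rho(R_u)$.

\emph{Large, almost linear twigs with $d_u\le D$.} Split $R_u$ into the rectangle on which $\chi_{W_u}$ has the expected signs and two exceptional rectangles, each of weight at most $w_\rho(R_u)/D$. By both parts of Lemma~\ref{lem:rect}, the twig contributes at most $3w_\rho(R_u)$. By \eqref{eq:cs}, the total is at most $3\sqrt N$.

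\emph{Large twigs with $d_u>D$.} By Lemma~\ref{lem:key}(a), $\E[d_u^2\mathbf 1_{d_u>D}]\le(Cs_3)^4/D^2\le1$. By \eqref{eq:cs} and Jensen's inequality, the expected total is at most $\sqrt N$.

\emph{The remaining large twigs.} By Lemma~\ref{lem:key}(d), their expected total is at most $D\cdot\delta\kappa/(4D)=\delta\kappa/4$.

\emph{Medium twigs.} Here $\E\,d_u^2\le(Cs_2)^2$. By \eqref{eq:cs}, the expected total is at most $Cs_2\sqrt{N'}\le\delta\kappa/4$.

\emph{Chunks.} Apply Lemma~\ref{lem:rect}(b) with $g=e$ to the two rectangles in \eqref{eq:two}. By \eqref{eq:cs} and Lemma~\ref{lem:key}(b), the expected total is at most $\sqrt{12M\psi(s_1)}\le\delta\kappa/4$.

Altogether, the expected absolute value of \eqref{eq:tele} is at most $12\sqrt N+3\delta\kappa/4\le\delta\kappa$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:key}

The quantities in parts (a) and (b) are bounded and depend on boundedly many variables. By (R2), it suffices to prove these parts for $\rho\sim\RR_p$ with $p=2^{-j}$, and then to double $C$ and $\psi$.

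\begin{proof}[Proof of part (a)]
Put $\theta=c_0^24^j$. If $\theta<1$, then $d(G|_\rho)\le t4^j\le t/c_0^2$.

Otherwise, apply Lemma~\ref{lem:split} to $G$ with all leaves marked, and stop at blocks with at most $\theta$ leaves. By part (c) of that lemma, at most $4t/c_0^2$ blocks have more than $\theta$ leaves. So $G$ is cut into $O(t)$ blocks. Each of them is a subformula, or gives two formulas when the constants $0$ and $1$ are substituted for $v'$.

These $O(t)$ formulas determine $G$, so every variable on which $G|_\rho$ depends is relevant for the restriction of one of them. By \eqref{eq:tal}, each has $\E\,d^4\le1+C_0$. Minkowski's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of part (b)]
The function $e$ is determined by the two formulas obtained by substituting constants for $v'$ in $F_{v_1}$. By (a), $\E\,d(e|_\rho)^4\le(2C)^4$. So we only have to consider small $s_1$, and we assume $s_1\le c_0^2$.

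Let $I(g)$ be the expected number of $i$ with $g(x)\ne g(x+e_i)$, for uniform $x$. Since a tiny twig exists, $s_14^j>1$. Hence $p'=c_0p/\sqrt{s_1}$ lies in $[p,1]$. Let $\rho'\sim\RR_{p'}$.

Consider an edge of the subcube of $\rho'$ along which $e$ changes. The first decisive twig differs between its two endpoints. Charge the edge to the endpoint $x$ at which this twig, say $G_i$, comes earlier. Then $G_i$ changes along the edge, so $x$ is charged at most $d(G_i|_{\rho'})$ times. Hence $I(e|_{\rho'})\le2\max_id(G_i|_{\rho'})$.

Each $G_i$ satisfies the hypothesis of \eqref{eq:tal} for $p'$, and together they have at most $4^j$ leaves. So
\[
 \E\max_id(G_i|_{\rho'})\le1+(C_0p'^24^j)^{1/4}=O(s_1^{-1/4}).
\]
Since $\E\,I(e|_\rho)=pI(e)=(p/p')\,\E\,I(e|_{\rho'})$, we get $\E\,I(e|_\rho)=O(s_1^{1/4})$.

A function that depends on exactly $d\ge1$ variables has $I\ge2^{-d}$. Thus, for every $T\geq1$,
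\[
 \E\,d(e|_\rho)^2\le T^22^T\cdot O(s_1^{1/4})+(2C)^4/T^2 .
\]
The infimum of the right-hand side over $T$ tends to $0$ with $s_1$.
\end{proof}

\begin{proof}[Proof of part (c)]
A given subformula is a medium twig for at most $U=1+\log_4(s_2/s_1)$ indices $j$. If it is one for some $j<J$, then it has fewer than $s_24^J$ leaves, and its parent is more than $s_3/s_2$ times as large. So a given leaf lies in a medium twig for at most
\[
 U\Big(1+\frac{J+\log_4s_2}{\log_4(s_3/s_2)}\Big)
\]
indices $j<J$. If first $s_3$ and then $J$ are large enough, this is at most $\xi J/3$. Sum over the leaves and apply Markov's inequality.
\end{proof}

Part (d) is where parities appear. They come from the following exchange property, which resembles the symmetric exchange axiom for delta-matroids \cite{Bou}.

\begin{claim}\label{cl:exchange}
Let $X,Y\subseteq\{0,1\}^V$ be nonempty. Suppose that for all $x\in X$ and $y\in Y$ there is an $i$ with
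\[
 x_i\ne y_i,\qquad x+e_i\in Y,\qquad y+e_i\in X .
\]
Then some $\chi_W$ is constant on $X$ and has the opposite value on $Y$.
\end{claim}

\begin{proof}
The hypothesis implies $X\cap Y=\emptyset$. Join $x\in X$ and $y\in Y$ if their Hamming distance is $1$. Let $\Gamma$ be a component of this bipartite graph, and let $W$ be the set of directions of its edges. Then $\chi_W$ changes sign along every edge of $\Gamma$, so it has the required property on $\Gamma$.

Let $\Gamma'$ be another component. Take $z\in\Gamma$ and $z'\in\Gamma'$ at minimum Hamming distance, and let $E$ be the set of coordinates in which they differ. They lie on the same side, for otherwise the hypothesis would give a neighbour of $z$ closer to $z'$.

Let $z+e_k$ be any neighbour of $z$. By minimality, $k\notin E$. The hypothesis, applied to $z+e_k$ and $z'$, gives an $i\in E\cup\{k\}$ such that $z'+e_i$ is a neighbour of $z'$. By minimality, $i\notin E$, so $i=k$. Thus $(z+e_k,z'+e_k)$ is again a closest pair, with the same set $E$.

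By connectivity, $E\cap W=\emptyset$, and flipping the coordinates in $E$ maps $\Gamma$ into $\Gamma'$ and preserves sides. By symmetry, it maps $\Gamma$ onto $\Gamma'$. Since this flip does not change $\chi_W$, the same $W$ and the same signs work on $\Gamma'$.
\end{proof}

For probability distributions $a,b$ on $\{0,1\}^V$, we measure the failure of the exchange property by
\[
 \Delta(a,b)=\sum_{x,y}\Big(a(x)b(y)-\sum_{i:\,x_i\ne y_i}b(x+e_i)\,a(y+e_i)\Big)_+ ,
\]
where $t_+=\max\{t,0\}$.

\begin{claim}\label{cl:robust}
There is an $\varepsilon=\varepsilon(D)>0$ with the following property. If $|V|\le D$ and $\Delta(a,b)<\varepsilon$, then there are $W\subseteq V$ and a sign $c$ with $a(\chi_W\ne c)\le D^{-2}$ and $b(\chi_W\ne-c)\le D^{-2}$.
\end{claim}

\begin{proof}
Put $\theta_0=D^{-2}2^{-D}$ and $\theta_{t+1}=\theta_t^2/(2D)$. Let $T=2^{D+1}$ and $\varepsilon=\theta_T^2/2$. Together, $a$ and $b$ take at most $T$ values, so for some $t\le T$ none of these values lies in $[\theta_{t+1},\theta_t)$.

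Let $X=\{x:a(x)\ge\theta_t\}$ and $Y=\{y:b(y)\ge\theta_t\}$. Then $a(X),b(Y)\ge1-D^{-2}$. For $x\in X$ and $y\in Y$ we have $a(x)b(y)\ge\theta_t^2$. Since $\Delta(a,b)<\theta_t^2/2$, some $i$ with $x_i\ne y_i$ satisfies $b(x+e_i)a(y+e_i)>\theta_{t+1}$. Both factors then exceed $\theta_{t+1}$, so both are at least $\theta_t$. Thus Claim~\ref{cl:exchange} applies to $X$ and $Y$.
\end{proof}

Now fix $\rho$ and a set $V$ of free variables. For a node $v$ of positive weight, let $a_v$ be the distribution of the $V$-part of $x\sim\alpha_\rho$ conditioned on $x\in A_v$. Define $b_v$ in the same way from $\beta_\rho$ and $B_v$. For a leaf $\ell$ of positive weight with variable $i$, let $a_\ell^-$ and $b_\ell^-$ be the marginals of $a_\ell$ and $b_\ell$ on $V\setminus\{i\}$, and put
\[
 \varphi_\ell=\sum_\sigma\sqrt{a_\ell^-(\sigma)\,b_\ell^-(\sigma)}\ \in[0,1].
\]
Leaves of weight zero are omitted from all sums below. The next claim says that if the $\varphi_\ell$ are close to $1$, then the exchange property almost holds.

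\begin{claim}\label{cl:defect}
Let $u$ have positive weight, and let $V$ be the set of variables on which $F_u|_\rho$ depends. Then, summing over the leaves $\ell$ of $F_u$,
\[
 w_\rho(R_u)\,\Delta(a_u,b_u)^2\ \le\ 4\sum_\ell w_\rho(R_\ell)(1-\varphi_\ell).
\]
\end{claim}

\begin{proof}
Put $t_\ell=w_\rho(R_\ell)^2/w_\rho(R_u)^2$. The rectangles $R_\ell$ partition $R_u$, so $\sum_\ell t_\ell=1$ and
\[
 a_u(x)b_u(y)=\sum_\ell t_\ell\,a_\ell(x)b_\ell(y).
\]

Suppose first that the variable $i$ of $\ell$ lies in $V$. Define the distribution $\nu_\ell(x,y)=b_\ell(x+e_i)a_\ell(y+e_i)$. The $i$-th bit is constant on $A_\ell$ and has the opposite value on $B_\ell$. So $\nu_\ell$ is supported on pairs with $x_i\ne y_i$, and
\[
 \sum_{x,y}\sqrt{a_\ell(x)b_\ell(y)\,\nu_\ell(x,y)}=\varphi_\ell^2 .
\]
Two distributions $\mu,\nu$ have total variation distance at most $\big(1-(\sum\sqrt{\mu\nu})^2\big)^{1/2}$. Hence
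\begin{equation}\label{eq:tv}
 \sum_{x,y}\big(a_\ell(x)b_\ell(y)-\nu_\ell(x,y)\big)_+\le\sqrt{1-\varphi_\ell^4}\le2\sqrt{1-\varphi_\ell}.
\end{equation}

If $i\notin V$, put $\nu_\ell=0$. In this case $\varphi_\ell=0$, because $F_u|_\rho$ is a function of the variables in $V$ and separates $A_\ell$ from $B_\ell$. So \eqref{eq:tv} holds again.

Grouping the leaves by their variable gives
\[
 \sum_\ell t_\ell\,\nu_\ell(x,y)\le\sum_{i:\,x_i\ne y_i}b_u(x+e_i)\,a_u(y+e_i).
\]
Therefore $\Delta(a_u,b_u)\le2\sum_\ell t_\ell\sqrt{1-\varphi_\ell}$. The claim follows from Jensen's inequality and $t_\ell\le\sqrt{t_\ell}=w_\rho(R_\ell)/w_\rho(R_u)$.
\end{proof}

Conversely, a leaf with $\varphi_\ell$ far from $1$ loses weight under further restriction.

\begin{claim}\label{cl:drop}
Let $\rho,\rho'$ and $r$ be as in (R1), let $V$ be any set of variables free in $\rho$, and let $\ell$ be a leaf of positive weight under $\rho$. Then
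\[
 \E\big[w_{\rho'}(R_\ell)\mid\rho\big]\ \le\ r\,w_\rho(R_\ell)\,\big(\varphi_\ell+r|V|\big).
\]
\end{claim}

\begin{proof}
Let $i$ be the variable of $\ell$. For each assignment $\sigma$ to $V\setminus\{i\}$, let $\mathcal E_\sigma$ be the event that $\rho'$ leaves $i$ free and fixes $V\setminus\{i\}$ to $\sigma$. Let $\mathcal E_*$ be the event that $\rho'$ leaves both $i$ and some other variable of $V$ free. Outside these events $i$ is fixed, and then $w_{\rho'}(R_\ell)=0$.

By (R1), with all expectations conditioned on $\rho$,
\[
 \E[\alpha_{\rho'}(A_\ell)\mathbf 1_{\mathcal E_\sigma}]\le r\,\alpha_\rho(A_\ell)\,a_\ell^-(\sigma),\qquad
 \E[\alpha_{\rho'}(A_\ell)\mathbf 1_{\mathcal E_*}]\le r^2|V|\,\alpha_\rho(A_\ell).
\]
The analogous bounds hold for $\beta$ and $B_\ell$. Apply Cauchy--Schwarz on each event and add up.
\end{proof}

\begin{proof}[Proof of part (d)]
Summing over all leaves of $F$, put
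\[
 \mu_j=\frac1{\kappa_j}\,\E\sum_\ell w_{\rho_j}(R_\ell).
\]
By \eqref{eq:cs}, $\mu_0\le\sqrt K$. A leaf of weight zero keeps weight zero under further restriction. Claim~\ref{cl:drop} with $V=\emptyset$, where $\varphi_\ell=1$, thus shows that $\mu_0\ge\mu_1\ge\cdots\ge0$.

Given $\rho_j$, call a twig $F_u$ at scale $j$ \emph{narrow} if $d(F_u|_{\rho_j})\le D$. For the leaves of a narrow twig, define $\varphi_\ell$ with $V$ the set of variables on which $F_u|_{\rho_j}$ depends. For all other leaves take $V=\emptyset$. Put
\[
 \Lambda_j=\frac1{\kappa_j}\,\E\sum_\ell w_{\rho_j}(R_\ell)(1-\varphi_\ell).
\]
Fix an integer $g\geq1$. For large $n$ we have $\kappa_{j+g}/\kappa_j\le2^{1-g}$, so Claim~\ref{cl:drop} gives
\[
 \mu_{j+g}\le\mu_j-\Lambda_j+2^{1-g}D\sqrt K .
\]
Summing over $j<J$ and telescoping, we obtain
\[
 \frac1J\sum_{j<J}\Lambda_j\ \le\ \frac{g\sqrt K}{J}+2^{1-g}D\sqrt K .
\]
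Let $\varepsilon=\varepsilon(D)$ be as in Claim~\ref{cl:robust}. If first $g$ and then $J$ are large enough, the right-hand side is at most $\xi\varepsilon^2/12$. Then $\Lambda_j\le\xi\varepsilon^2/4$ for all but at most $J/3$ of the indices $j<J$.

By Claim~\ref{cl:robust}, a narrow twig of positive weight that is not almost linear has $\Delta(a_u,b_u)\ge\varepsilon$. By Claim~\ref{cl:defect}, these twigs have expected total weight at most $4\Lambda_j\kappa_j/\varepsilon^2\le\xi\kappa_j$.
\end{proof}

\section{$\MOD_q$ vs.\ parity}\label{sec:mod}

In this section we use the cube setting, where $\rho_j\sim\RR_{2^{-j}}$.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Choose $\lambda$ with $H(\lambda)+3\lambda<\tau$, and apply Theorem~\ref{thm:main} with $\delta=\lambda\tau/16$. For $P=F^{-1}(0)$ and $Q=F^{-1}(1)$ we have $u_P(S)=\frac12\widehat{f|_\rho}(S)=-v_Q(S)$ whenever $S\ne\emptyset$. Since $\gamma_\rho(\emptyset)=0$,
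\[
 \form{P\times Q}_{\gamma_\rho}=-\tfrac14\sum_S\gamma_\rho(S)\,\widehat{f|_\rho}(S)^2 .
\]
With probability $1-o(1)$ we have $m\ge\kappa_j/2$. In that case let $\SSS_\rho=\{S:\gamma_\rho(S)<\lambda m\}$, which has at most $2^{\tau m}$ elements for large $n$. Otherwise let $\SSS_\rho=\emptyset$. The expected Fourier weight outside $\SSS_\rho$ is at most $8\delta/\lambda+o(1)\le\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
Let $\zeta\ne\pm1$ be a $q$-th root of unity, and let $\vartheta=\frac12\max\{|1+\zeta|,|1-\zeta|\}<1$. On a subcube with $m$ free variables, all Fourier coefficients of $\zeta^{|x|}$ have modulus at most $\vartheta^m$. Take any $\tau>0$ with $2^{\tau/2}\vartheta<1$. By Theorem~\ref{thm:structure} and Cauchy--Schwarz, $f=(-1)^F$ satisfies
\[
 \big|\E_x f(x)\zeta^{|x|}\big|\ \le\ \E_\rho\big(2^{\tau/2}\vartheta\big)^m+\sqrt\tau\ =\ \sqrt\tau+o(1).
\]
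Since $\tau$ can be arbitrarily small and $\E_x\zeta^{|x|}=o(1)$, we get $\E_xF(x)\zeta^{|x|}=o(1)$, uniformly in $F$.

Now $\MOD_q^n(x)=\frac1q\sum_{\zeta^q=1}\zeta^{|x|}$. Let $h(x)$ be the part of this sum that comes from $\zeta=\pm1$. Then $h\le1/q$ for odd $q$ and $h\le2/q$ for even $q$, so $h\le1/2$ in either case. Therefore
\begin{align*}
 \Pr[F=\MOD_q^n]&=\Pr[\MOD_q^n=0]+\E\big[F\cdot(2\,\MOD_q^n-1)\big]\\
 &=1-\tfrac1q+\E\big[F\cdot(2h-1)\big]+o(1)\ \le\ 1-\tfrac1q+o(1).\qedhere
\end{align*}
\end{proof}

\section{Symmetric functions vs.\ parity}\label{sec:sym}

We now use the slice setting. The following lemma shows that no gauge can make the form small on the two slices.

\begin{lemma}\label{lem:slices}
There are $\lambda,c>0$ such that the following holds for all large $m=2k$. Let $\rho$ have $m$ free variables, and let $P$ and $Q$ be the supports of $\alpha_\rho$ and $\beta_\rho$. Then every $\lambda$-gauge $\gamma$ satisfies $|\form{P\times Q}_\gamma|\ge cm$.
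\end{lemma}

\begin{proof}
On the free variables, $P$ and $Q$ consist of the points of weight $k-1$ and $k+1$. Complementation exchanges them, so $v_Q(S)=(-1)^{|S|}u_P(S)$. Since they are disjoint, $\sum_Su_P(S)v_Q(S)=0$. Hence
\begin{equation}\label{eq:slice}
 -\form{P\times Q}_\gamma=\sum_S\big(\lambda m-\gamma(S)\big)(-1)^{|S|}\,u_P(S)^2 .
\end{equation}

The value $u_P(S)$ depends only on $|S|$. Let $\pi_i=\sum_{|S|=i}u_P(S)^2$, so that $\sum_i\pi_i=1$. For $x\in P$, the sum $\sum_{|S|=i}\chi_S(x)$ is the coefficient $K_i$ of $z^i$ in $(1-z^2)^{k-1}(1+z)^2$. Thus
\[
 \pi_i=2^{-m}|P|\,K_i^2\Big/\binom mi,\qquad
 |K_{2t}|=\binom kt\Big|1-\frac{2t}k\Big|,\qquad
 |K_{2t+1}|=2\binom{k-1}t .
\]
With $c_t=\binom{2t}t4^{-t}$, this simplifies to
\[
 \pi_{2t}=\frac k{k+1}\,c_tc_{k-t}\Big(1-\frac{2t}k\Big)^2,\qquad
 \pi_{2t+1}=c_tc_{k-1-t}\,\frac{(2t+1)(2k-2t-1)}{k(k+1)} .
\]
Using $\frac1{2\sqrt{t+1}}\le c_t\le\frac1{\sqrt{2t+1}}$, we obtain
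\[
 \pi_{2t}\ge\frac1{32\sqrt{(t+1)(k+1)}}\quad(t\le k/4),\qquad\qquad\pi_{2t+1}\le\frac2m .
\]

The sets of even size contribute nonnegative terms to \eqref{eq:slice}. Those of size at most $\lambda m/2$ have $\gamma(S)\le\lambda m/2$. So the even sets contribute at least
\[
 \frac{\lambda m}2\sum_{t\le\lambda k/2}\pi_{2t}\ \ge\ \lambda m\cdot\frac{\sqrt\lambda}{128}.
\]

For the sets of odd size, put $\theta=\lambda^{2/3}$. Take $\lambda$ so small that $\theta<1/2$ and $H(\theta)>H(\lambda)+3\lambda$. The odd levels $i\le\theta m$ and $i\ge(1-\theta)m$ have total mass at most $2\theta+o(1)$. A set $S$ on any other level has
\[
 u_P(S)^2\le\binom m{|S|}^{-1}\le2^{-(H(\theta)-o(1))m}.
\]
Since $\gamma$ is a gauge, the sets on these levels with $\gamma(S)<\lambda m$ have total mass $o(1)$.

Hence \eqref{eq:slice} is at least $\lambda m\big(\sqrt\lambda/128-2\lambda^{2/3}-o(1)\big)$. For small $\lambda$ this is $\Omega(m)$.
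\end{proof}

\begin{theorem}\label{thm:slices}
Let $n$ be even. A formula that is $0$ on all inputs of weight $n/2-1$ and $1$ on all inputs of weight $n/2+1$ has $\omega(n^2)$ leaves.
\end{theorem}

\begin{proof}
Suppose that for some $K$ and arbitrarily large $n$ there is such a formula $F$ with at most $Kn^2$ leaves. Apply Theorem~\ref{thm:main} with $\lambda$ from Lemma~\ref{lem:slices} and $\delta=c/2$. For every $\rho=\rho_j$, the form of $F^{-1}(0)\times F^{-1}(1)$ equals that of the rectangle $P\times Q$ in the lemma. So $c(\kappa_j-2)\le c\kappa_j/2$, which is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
If the conclusion fails, there are weights $t$ and $t+2$ in $[\delta n,(1-\delta)n]$ on which $f$ takes different values. Put $k=\min\{t+1,n-t-1\}\ge\delta n$. Fix $t+1-k$ variables to $1$ and $n-t-1-k$ variables to $0$, and negate the function if necessary. We obtain a function of $2k$ variables that is $0$ on weight $k-1$ and $1$ on weight $k+1$. It has a formula with at most $(K/\delta^2)k^2$ leaves, which for large $n$ contradicts Theorem~\ref{thm:slices}.
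\end{proof}

\section{Conclusion}

We have shown that Khrapchenko's bound is not tight for counting modulo any $q\ge3$, and that on the middle weights parity is the only nonconstant symmetric function with formulas of quadratic size, up to negation. The gain we prove is unbounded, but it is very slow, mainly because of the constant $\varepsilon(D)$ in Claim~\ref{cl:robust}. The following questions remain open.
\begin{itemize}
\item Is $L(\MOD_4^n)=\Theta(n^2\log^2n)$? The total weight of the leaves bounds $\sqrt{L}$ from below. A loss of order $n$ in this weight (normalised back to $n$ variables) at each of $\log n$ scales would give exactly this bound.
\item Is $L(\MOD_3^n)\ge n^{2+\varepsilon}$ for some $\varepsilon>0$? Our argument does not distinguish $q=3$ from $q=4$, so this needs a further idea.
\item How small is the correlation between formulas of quadratic size and $\MOD_q^n$? We only show that it tends to zero.
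\end{itemize}

\end{document}
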